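\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{The conformal dimension of critical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30L10 (Primary) 60K35, 28A78 (Secondary)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
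\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract} I study how far quasisymmetric maps can lower the dimension of scaling limits of critical percolation clusters on the triangular lattice. As a subset of the plane, such a limit almost surely has conformal dimension at least $1+c$, where $c>0$ is an absolute constant. If the distance between two vertices is instead the least diameter of an open path joining them, then the limit has conformal dimension exactly $1$.

The lower bound comes from an extension of a theorem of Mackay: annular connectivity is only needed at a positive proportion of scales, and these scales may vary from point to point.
\end{abstract}

\maketitle

\section{Introduction}

Two metrics $d$ and $d'$ on a set $X$ are \emph{quasisymmetrically equivalent} if, for some homeomorphism $\eta$ of $[0,\infty)$,
\begin{displaymath} d(x,y)\le t\,d(x,z)\quad\Longrightarrow\quad d'(x,y)\le \eta(t)\,d'(x,z) \end{displaymath}
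whenever $x,y,z\in X$ and $t>0$. The \emph{conformal dimension} $\Cdim X$, which goes back to P.~Pansu \cite{Pa}, is the infimum of the Hausdorff dimensions of $(X,d')$ over all such $d'$. A connected space with more than one point has conformal dimension at least $1$. Exact values are rarely available, and the first problem for any given space is to decide whether this trivial bound is the truth.

For spaces which look alike at all locations and scales, the decision rests on local cut points. Write $A(x,r,R):=\{y: r\le d(x,y)\le R\}$. A connected space is \emph{annularly linearly connected} if there is $L\geq 1$ such that any two points of any annulus $A(x,r,2r)$ are joined by an arc in $A(x,r/L,2Lr)$. J.~Mackay \cite{Ma} proved the following:

\begin{thm}[Mackay, 2010]\label{mackay} A complete, doubling, annularly linearly connected metric space with more than one point has conformal dimension strictly greater than $1$. \end{thm}

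In the opposite direction, M.~Carrasco Piaggio \cite{CP} showed that a compact, doubling, linearly connected space has conformal dimension $1$ if every annulus $A(x,r,2r)$ can be cut by removing a bounded number of points.

Both results ask for one constant to serve at every location and scale. This makes them unsuitable for the fractals of probability theory, where unlikely configurations do occur somewhere, and conformal dimension has been investigated for only a few of those. Rossi and Suomala \cite{RS} showed that the dimension of Mandelbrot's fractal percolation can be lowered. Binder, Hakobyan and Li \cite{BHL} proved that the dimension of the Brownian graph cannot, and they raised the corresponding question for SLE curves, the scaling limits of interfaces in critical lattice models. Recently, Miller and Tian found that the Brownian tree has conformal dimension $1$ \cite{MT1}, and that the Brownian sphere has conformal dimension $2$ \cite{MT2}.

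This paper deals with the clusters of the most basic critical lattice model. Declare each vertex of the triangular lattice of mesh $\delta>0$ \emph{open} or \emph{closed}, independently and with equal probabilities. A lattice path is open (closed) if all its vertices are, and a \emph{cluster} is a component of the graph spanned by the open vertices.

\begin{definition}\label{limits} For each $\delta$, let $C_\delta$ be a cluster contained in the closed unit disc, selected by an arbitrary measurable rule. (If there is no such cluster, put $C_\delta=\{0\}$.) A \emph{Euclidean scaling limit} is a limit in law of $C_\delta$, along a sequence $\delta\to0$, with respect to the Hausdorff metric.

For vertices $u,v\in C_\delta$, let $d_\delta(u,v)$ be the least Euclidean diameter of an open path from $u$ to $v$. An \emph{inner scaling limit} is a limit in law of $(C_\delta,d_\delta)$, along a sequence $\delta\to0$, with respect to the Gromov--Hausdorff metric. \end{definition}

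Limits of both kinds exist by tightness (see Lemma \ref{packing} for the second kind). If, say, $C_\delta$ is chosen to have the largest possible diameter, then the limits almost surely contain more than one point. The Euclidean limits are described by the conformal loop ensemble $\mathrm{CLE}_6$, see \cite{CN,CCK}, whose gasket has Hausdorff dimension $91/48$ \cite{MSW}. As far as I am aware, no lower bound other than $1$ was known for their conformal dimension.

There is a good reason to guess that the answer is $1$. The number of disjoint open paths crossing $A(x,r,2r)$ stays tight as $\delta\to0$, so a cluster is typically cut by a bounded number of vertices, just as in Carrasco Piaggio's theorem. The first main theorem says that the guess is wrong:

\begin{thm}\label{main1} There is an absolute constant $c>0$ with the following property. Let $K$ be a Euclidean scaling limit. Almost surely, if $K$ is not a point, then
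\begin{displaymath} \Cdim K\ge 1+c, \end{displaymath}
and the same bound holds for every non-empty relatively open subset of $K$. \end{thm}

The second main theorem says that it becomes right when distances are measured within the cluster:

\begin{thm}\label{main2} Let $X$ be an inner scaling limit. Almost surely, if $X$ is not a point, then $\Cdim X=1$. \end{thm}

The difference is caused by single closed vertices. Two parts of a cluster which are adjacent to the same closed vertex stay apart in the inner limit, but touch in the Euclidean one. Such contacts provide a way around a cutting vertex, unless the vertex is surrounded by six arms: two open ones, and two closed ones on either side. That six arms are too expensive to occur at all scales is a familiar fact in the study of cluster boundaries, see \cite{ADA,CN}. It leads to the following weak substitute for Mackay's hypothesis.

\begin{definition}\label{bypass} An annulus $A(x,r,R)$ in a compact metric space $X$ is \emph{bypassed} if there are an open set $U\subset X$ and a compact connected set $D\subset X$ such that
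\begin{displaymath} \{y:d(x,y)<r\}\subset U\subset \{y:d(x,y)\le R\}\quad\text{and}\quad \partial U\subset D\subset A(x,r,R). \end{displaymath}
\end{definition}

The property persists when $r$ is decreased or $R$ is increased.

\begin{thm}\label{general} Let $X$ be a compact, connected, doubling metric space with more than one point, and let $0<\lambda\le 1/100$ and $0<\theta\le1$. Assume that
\begin{equation}\label{density} \liminf_{n\to\infty}\frac1n\,\#\{1\le k\le n: A(x,\lambda^{k+1},\lambda^k)\text{ is bypassed}\}\ge\theta \end{equation}
for every $x\in X$. Then every non-empty open subset of $X$ has conformal dimension at least $1+c$, where $c>0$ depends only on $\lambda$, $\theta$ and the doubling constant. \end{thm}

For compact spaces this contains Theorem \ref{mackay}. The hypothesis relates to Mackay's much as the mean porosity of Koskela and Rohde \cite{KR} relates to porosity. The plan of the proof is also Mackay's: find a well spread family of connected sets, and apply an argument of Pansu. He obtains the family by repeatedly splitting arcs into pairs of separated arcs, which calls for room along the whole arc at once. Here, a continuum is instead pushed off a randomly chosen sparse set of points at each scale. The resulting continua need not be disjoint, and each point profits from its own good scales, regardless of what happens elsewhere.

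Theorem \ref{main1} follows at once from Theorem \ref{general} and the next statement.

\begin{proposition}\label{percBypass} There are absolute constants $\lambda\in(0,1/100]$ and $\theta>0$ such that, almost surely, a Euclidean scaling limit $K$ is either a point, or a continuum satisfying \eqref{density} at every $x\in K$. \end{proposition}

The proposition also identifies the topology of $K$.

\begin{cor} Almost surely, if $K$ is not a point, then it is homeomorphic to the Sierpi\'nski carpet. In particular, it is not conformally removable. \end{cor}

\begin{proof} By Whyburn's theorem \cite{Wh}, a planar continuum is homeomorphic to the carpet if it is nowhere dense, locally connected, and has no local cut points. Proposition \ref{arms}(a) below shows that a fixed point of the plane almost surely does not belong to a non-degenerate $K$, so $K$ is nowhere dense.

Let $x\in K$, and take $U,D$ as in Definition \ref{bypass} with $R$ small. Every component of $\overline U$ meets $\partial U$, so $\overline U\cup D$ is a small connected neighbourhood of $x$. Hence $K$ is locally connected. Finally, suppose that $V$ is a connected open neighbourhood of $x$, and that $V\setminus\{x\}$ splits into disjoint non-empty open sets $V_1,V_2$. The sets $V_i\cup\{x\}$ are connected, so both $V_1$ and $V_2$ meet $\partial U$ if $R$ is small enough. This is impossible, because $D$ is then a connected subset of $V\setminus\{x\}$.

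The last claim is a theorem of Ntalampekos \cite{Nt}: no planar set homeomorphic to the carpet is conformally removable. \end{proof}

Two questions are not settled here. The constant $c$ is not explicit, and I cannot determine the value of $\Cdim K$. Also, Theorem \ref{main2} concerns the metric $d_\delta$, and says nothing about limits of the rescaled graph distance.

\section{Proof of the general lower bound}

The only property of quasisymmetries needed in this section is the following, see \cite[Proposition 10.8]{He}. Diameters in the metric $d'$ are denoted by $\diam'$.

\begin{proposition}\label{qs} Let $d,d'$ be quasisymmetrically equivalent, with associated homeomorphism $\eta$. If $A\subset A'$ and $0<\diam A\le\diam A'<\infty$, then
\begin{displaymath} \diam' A'\le 2\eta\left(\frac{\diam A'}{\diam A}\right)\diam' A<\infty. \end{displaymath}
\end{proposition}

Throughout the paper, balls $B(x,r)$ are closed, and $5B$ is the ball with the same centre as $B$ and five times the radius. I write $F\lesssim G$ if $F\le CG$ for a constant $C$ depending only on parameters already fixed, and $F\sim G$ if $F\lesssim G\lesssim F$. Given $\lambda$, I abbreviate $r_k:=\lambda^k$.

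\begin{proof}[Proof of Theorem \ref{general}] Fix a non-empty open set $V\subset X$. The first task is to construct a random non-degenerate continuum $\Gamma\subset V$ such that, for every $x\in X$,
\begin{equation}\label{spread} \Prob(\Gamma\cap B(x,\rho)\ne\emptyset)\le\rho^\sigma\quad\text{for all sufficiently small }\rho>0. \end{equation}
Here $\sigma\in(0,1)$ depends only on $\lambda$, $\theta$ and the doubling constant, while the threshold for $\rho$ may depend on $x$.

Since $X$ is a continuum, $V$ contains a non-degenerate continuum $\Gamma_*$. Choose $k_0\geq 1$ so that $100r_{k_0}$ is less than both $\diam\Gamma_*$ and $\dist(\Gamma_*,X\setminus V)$. For $k\ge k_0$, let
\begin{displaymath} G_k:=\{x\in X: A(x,r_{k+1},r_k)\text{ is bypassed}\}, \end{displaymath}
and let $Y_k$ be a maximal $r_{k+1}/2$-separated subset of $G_k$. For $y\in Y_k$, fix sets $U_{k,y}$ and $D_{k,y}$ as in Definition \ref{bypass}. By doubling, the points of $Y_k$ can be given colours $1,\ldots,M$ in such a way that points of the same colour are more than $3r_k$ apart. The number $M$ depends only on $\lambda$ and the doubling constant.

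Let $\xi_k$, $k\ge k_0$, be independent and uniformly distributed on $\{0,1,\ldots,M\}$. Starting from $\Gamma_{k_0-1}:=\Gamma_*$, define $\Gamma_k$ as follows. If $\xi_k=0$, then $\Gamma_k:=\Gamma_{k-1}$. Otherwise, for every $y\in Y_k$ of colour $\xi_k$ such that $U_{k,y}$ meets $\Gamma_{k-1}$, remove $U_{k,y}$ from $\Gamma_{k-1}$, and then add $D_{k,y}$.

These operations take place in the disjoint balls $B(y,r_k)$. So, performing any number of them moves the set by at most $2r_k$ in the Hausdorff metric. By the choice of $k_0$, all the sets which arise have diameter at least $\frac12\diam\Gamma_*$, and none of them fits inside any $U_{k,y}$. Each operation also preserves connectedness. Indeed, if a continuum $\Gamma'$ meets both $U_{k,y}$ and its complement, then every component of $\Gamma'\setminus U_{k,y}$ meets $\partial U_{k,y}\subset D_{k,y}$. Consequently, the sets $\Gamma_k$ converge to a non-degenerate continuum $\Gamma\subset V$.

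Now fix $x\in X$ and $k\ge k_0$ with $x\in G_k$. Pick $y\in Y_k$ with $d(x,y)\le r_{k+1}/2$, and let $i$ be its colour. On the event
\begin{equation}\label{event} \{\xi_k=i\text{ and }\xi_{k+1}=0\}, \end{equation}
one has $\dist(y,\Gamma_{k+1})\ge r_{k+1}$, and therefore
\begin{displaymath} \dist(x,\Gamma)\ge \frac{r_{k+1}}{2}-\sum_{j\ge k+2}2r_j>r_{k+2}. \end{displaymath}
The event \eqref{event} has probability $\beta:=(M+1)^{-2}$, and the events belonging to indices $k$ of the same parity are independent. If $n$ is large, \eqref{density} provides at least $\theta n/4$ indices $k\in[k_0,n]$ of the same parity with $x\in G_k$. Hence
\begin{displaymath} \Prob(\Gamma\cap B(x,r_{n+2})\ne\emptyset)\le(1-\beta)^{\theta n/4}. \end{displaymath}
This gives \eqref{spread}, with $\sigma$ defined by $\lambda^\sigma=(1-\beta)^{\theta/8}$.

The rest is a version of Pansu's argument \cite{Pa}, see also \cite{Bo}. As in \cite{Or}, an efficient cover in the new metric is converted into disjoint balls in the old one, and no measure on the set itself is required. By doubling, there is $s>0$ such that $\rho$-separated subsets of $X$ have $\lesssim\rho^{-s}$ points for $\rho\le1$. Put
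\begin{displaymath} t:=\frac{s+1}{s+1-\sigma}>1\quad\text{and}\quad t':=\frac{t}{t-1}=\frac{s+1}{\sigma}. \end{displaymath}
Let $d'$ be a metric on $V$ which is quasisymmetrically equivalent to $d$. It suffices to show that the Hausdorff measure $\calH^t(V,d')$ is positive. Suppose that it vanishes, and fix $\epsilon>0$. From now on, balls are taken in $(V,d)$.

Let $V_m$ consist of those $x\in V$ for which the inequality in \eqref{spread} holds for all $\rho\le 1/m$. Thus $V=\bigcup_{m\geq 1} V_m$. Cover $V_m$ by countably many non-empty sets $A\subset V_m$ with $\sum(\diam' A)^t<2^{-m}\epsilon$. Taking the $d'$-diameters small enough, one may also arrange that $\diam A\le 1/(5m)$, by Proposition \ref{qs} with $A'=V$. Enclose each $A$ in a ball $B$ of radius $\diam A$, centred in $A$. Then $\diam'(5B)\le2\eta(10)\diam' A$. If $A$ is a singleton, use instead a positive radius as small as desired.

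Apply the $5r$-covering theorem to all these balls, for all $m$ together. The result is a disjoint family $B_j=B(x_j,\rho_j)$, with $\rho_j \le 1$, such that the balls $5B_j$ cover $V$, and
\begin{displaymath} \sum_j(\diam' 5B_j)^t\lesssim\epsilon,\qquad \Prob(\Gamma\cap 5B_j\ne\emptyset)\le(5\rho_j)^\sigma. \end{displaymath}
By disjointness, $\lesssim 2^{ls}$ of the radii lie in $(2^{-l-1},2^{-l}]$, so $\sum_j\rho_j^{s+1}\lesssim1$. The diameter of a continuum is at most the sum of the diameters in any countable cover. Hence, by H\"older's inequality,
\begin{align*} \E[\diam'\Gamma]&\le\sum_j\diam'(5B_j)\,\Prob(\Gamma\cap5B_j\ne\emptyset)\\
&\lesssim\Big(\sum_j(\diam' 5B_j)^t\Big)^{1/t}\Big(\sum_j\rho_j^{s+1}\Big)^{1/t'}\lesssim\epsilon^{1/t}. \end{align*}
The left hand side is positive and independent of $\epsilon$, which is a contradiction. \end{proof}

\section{Proof of the first main theorem}

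A lattice path \emph{crosses} a planar annulus $A(x,r,R)$ if it has vertices $u,v$ with $|u-x|\le r$ and $|v-x|\ge R$. Every crossing contains one which stays within distance $\delta$ of the annulus. The annulus has \emph{six arms} if it is crossed by six disjoint paths, each of them open or closed, and both kinds occur. Here is everything that will be quoted from percolation theory:

\begin{proposition}\label{arms} There are absolute constants $C,\epsilon>0$ such that the following hold for $x\in\R^2$, $r\ge100\delta$ and $R\ge2r$.
\begin{itemize}
\item[(a)] $A(x,r,R)$ has an open crossing with probability at most $C(r/R)^\epsilon$.
\item[(b)] $A(x,r,2r)$ has $m$ disjoint open crossings with probability at most $(1-\epsilon)^m$.
\item[(c)] $A(x,r,R)$ has six arms with probability at most $C(r/R)^{2+2\epsilon}$.
\end{itemize}
\end{proposition}

Parts (a) and (b) are the Russo--Seymour--Welsh estimate and the van den Berg--Kesten inequality. Part (c) is the bound $C(r/R)^2$ for five arms \cite{KSZ}, combined with (a) and Reimer's inequality \cite{Re}. These tools are all presented in \cite{No}.

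The proposition is only used to show that most configurations obey two bounds at every point. For the rest of the paper, fix $\theta>0$ with $(2+\epsilon)(1-\theta)\ge2+\epsilon/2$. Then fix $\lambda\le 1/1000$ so small that
\begin{displaymath} C(16\lambda)^{2+2\epsilon}\le\lambda^{2+\epsilon}\quad\text{and}\quad\lambda^{\epsilon/2}\le1/4. \end{displaymath}
As before, $r_k=\lambda^k$. Let $Z_k:=r_k\Z^2\cap B(0,1+r_k)$, so that every point of $B(0,1)$ is within distance $r_k$ of $Z_k$.

An index $k\ge1$ is \emph{quiet} at $x$ if $A(x,3r_{k+1},r_k/3)$ does not have six arms. Further, $M_k(x)$ denotes the maximal number of disjoint open paths of diameter at least $8r_k$ in $B(x,100r_{k-1})$. For $N\geq 1$, call a configuration \emph{$N$-regular} if, for all $x\in B(0,1)$ and all $n\ge N$ with $r_{n+1}\ge100\delta$,
\begin{equation}\label{R1} \#\{1\le k\le n: k\text{ is quiet at }x\}\ge\theta n \end{equation}
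and
\begin{equation}\label{R2} \sum_{k=1}^nM_k(x)\le C_0n. \end{equation}
Here $C_0\geq 1$ is the absolute constant from the next lemma.

\begin{lemma}\label{regular} If $C_0$ is large enough, then the configuration fails to be $N$-regular with probability $\lesssim2^{-N}$, uniformly in $\delta$. \end{lemma}

\begin{proof} Fix $n$ with $r_{n+1}\ge100\delta$. It suffices to show that \eqref{R1} or \eqref{R2} fails for some $x$ with probability $\lesssim2^{-n}$. To each $x\in B(0,1)$, associate $z\in Z_{n+1}$ with $|x-z|\le r_{n+1}$. Note that $\#Z_{n+1}\lesssim\lambda^{-2n}$.

If $k\le n$ is not quiet at $x$, then $A(z,4r_{k+1},r_k/4)$ has six arms. For fixed $z$, these $n$ events are independent, and each has probability at most $\lambda^{2+\epsilon}$. So, more than $(1-\theta)n$ of them occur with probability at most
\begin{displaymath} 2^n\lambda^{(2+\epsilon)(1-\theta)n}\le2^{-n}\lambda^{2n}. \end{displaymath}
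Summing over $z$ takes care of \eqref{R1}.

Next, let $M_k'(z)$ be the maximal number of disjoint open paths of diameter at least $r_k$ in $A(z,2r_k,101r_{k-1})$. A path of diameter at least $8r_k$ has a vertex $v$ with $|v-z|\ge4r_k$. Following it from $v$ until it leaves $B(v,r_k)$ shows that $M_k(x)\le M_k'(z)$ for $k\le n$. Every path counted by $M_k'(z)$ crosses one of boundedly many fixed annuli $A(y,r_k/10,r_k/5)$. Hence, by Proposition \ref{arms}(b), there is an absolute $\tau>0$ with $\E \exp(2\tau M_k'(z))\le2$. The variables $M_k'(z)$ with $k$ even are independent, since their annuli are disjoint, and the same is true for $k$ odd. The Cauchy--Schwarz and Markov inequalities now give
\begin{displaymath} \Prob\Big(\sum_{k=1}^nM_k'(z)>C_0n\Big)\le2^ne^{-\tau C_0n}\le2^{-n}\lambda^{2n}, \end{displaymath}
if $C_0$ is large. Sum over $z$ once more. \end{proof}

Lemma \ref{regular} removes all randomness from the problem. Let $\mathcal S_{N,j}$ be the closure, in the Hausdorff metric, of the collection consisting of $\{0\}$ and all clusters in $B(0,1)$ of $N$-regular configurations of mesh less than $1/j$. By the portmanteau theorem, $\Prob(K\notin\mathcal S_{N,j})\lesssim2^{-N}$ for all $j$, and these sets decrease in $j$. Thus, almost surely, $K\in\bigcap_j\mathcal S_{N,j}$ for some $N$. The same reasoning works in the Gromov--Hausdorff metric. \emph{It therefore suffices to prove Proposition \ref{percBypass} and Theorem \ref{main2} for a non-degenerate limit of a deterministic sequence of clusters $C_\delta\subset B(0,1)$, $\delta\to0$, taken from $N$-regular configurations with $N$ fixed.}

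The next lemma explains what quiet indices are good for.

\begin{lemma}\label{bridge} Let $r\ge100\delta$ and $R\ge100r$, and assume that $A(x,3r,R/3)$ does not have six arms. Let $W$ be the set of vertices in $A(x,r,R)$. If $\gamma_1,\gamma_2$ are open paths in $W$ which cross $A(x,2r,R/2)$, then they are joined by a path in $W$ with at most one closed vertex. \end{lemma}

\begin{proof} For $v\in W$, let $T(v)$ be the least number of closed vertices on a path in $W$ from $\gamma_1$ to $v$. Then $T=0$ on $\gamma_1$. Suppose that $T\ge2$ on $\gamma_2$. In particular, the paths are disjoint. Regarded as polygonal curves, they contain two arcs which divide $A':=A(x,2r,R/2)$ into topological rectangles $Q_1$ and $Q_2$.

Identify each vertex with its hexagon in the dual tiling. For $j\in\{1,2\}$, let $\Sigma_j$ be the union of the edges shared by a hexagon with $T<j$ and a hexagon with $T\ge j$. By the definition of $T$, the latter hexagon corresponds to a closed vertex with $T=j$.

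The set $\Sigma_j$ avoids $\gamma_1\cup\gamma_2$, and separates the two sides of $Q_i$ lying on $\gamma_1$ and $\gamma_2$. So, $\Sigma_j\cap Q_i$ contains an arc joining the two circular sides. Take a subarc which runs between the boundary circles of $A(x,2r+2\delta,R/2-2\delta)$ within that annulus. The hexagons with $T\geq j$ along this subarc form a closed path, on which $T=j$, and which crosses $A(x,3r,R/3)$. Their union is connected, lies in the interior of $A'$, and avoids the open paths $\gamma_1,\gamma_2$. Hence it lies in the interior of $Q_i$.

The four choices of $(i,j)$ give four disjoint closed crossings of $A(x,3r,R/3)$. Together with $\gamma_1$ and $\gamma_2$ they are six arms, contrary to the hypothesis. \end{proof}

\begin{proof}[Proof of Proposition \ref{percBypass}] Let $C_\delta\to K$ be a deterministic sequence as above. As a limit of continua, $K$ is a continuum. Fix $x\in K$ and $n\ge N$. After passing to a subsequence, the set $J$ of quiet indices $k\le n$ at $x$ is independent of $\delta$, and $\#J\ge\theta n$ by \eqref{R1}. I claim that
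\begin{equation}\label{twoQuiet} i,j\in J,\ \ i<j,\ \ r_i<\tfrac12\diam K\quad\Longrightarrow\quad A(x,r_{j+1},r_i)\text{ is bypassed in }K. \end{equation}
Write $A:=A(x,r_{j+1},r_i)\subset\R^2$, and take $U:=\{y\in K:|y-x|<r_{i+1}\}$. It is enough to show that any two points $y,y'\in K$ at distance $r_{i+1}$ from $x$ lie in the same component of $K\cap A$, for this component can then serve as $D$.

Since $x\in K\not\subset B(x,r_i)$, for small $\delta$ the cluster $C_\delta$ contains a crossing $\gamma_0$ of $A$ which stays within distance $\delta$ of $A$. Choose vertices $y_\delta\in C_\delta$ tending to $y$, and let $\gamma$ be a path in $C_\delta$ from $y_\delta$, stopped at its first vertex outside $A$. Depending on the side through which it exits, $\gamma$ crosses $A(x,2r_{l+1},r_l/2)$ for $l=i$ or $l=j$. The path $\gamma_0$ crosses both of these annuli. Lemma \ref{bridge}, applied to suitable subpaths, joins $\gamma$ to $\gamma_0$ by a path with vertices in $A$, at most one of them closed. Every open vertex of this path is connected along it either to $\gamma$ or to $\gamma_0$ by open vertices, and so belongs to $C_\delta$.

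Repeating this for $y'$, one finds a continuum which contains $y_\delta$ and $y_\delta'$, and lies within distance $2\delta$ of both $C_\delta$ and $A$. Any subsequential limit of these continua is a continuum in $K\cap A$ containing $y$ and $y'$. This proves \eqref{twoQuiet}.

Finally, fix an integer $L\ge2/\theta$, take $n=mL-1$, and divide $\{0,\ldots,n\}$ into the $m$ blocks $\{kL,\ldots,kL+L-1\}$. If $g$ of the blocks contain two or more elements of $J$, then $\theta(mL-1)\le m+Lg$, so $g\ge\theta m/2-1$. For each such block, apart from a number depending only on $\diam K$, the annulus $A(x,r_{(k+1)L},r_{kL})$ is bypassed by \eqref{twoQuiet}. This conclusion concerns $K$ alone, and holds for all large $m$. So, \eqref{density} is valid with the parameters $\lambda^L$ and $\theta/2$. \end{proof}

\section{Proof of the second main theorem}

Let $(C_\delta,d_\delta)\to(X,d)$ be a deterministic sequence coming from $N$-regular configurations, where $X$ is not a point. The space $X$ is connected, because any two vertices of $C_\delta$ are joined by a chain with steps of length $\delta$. Thus $\Cdim X\ge1$.

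For the converse, I construct a metric from weights attached to locations and scales, as in Carrasco Piaggio's description of the conformal gauge \cite{CP2}; Miller and Tian \cite{MT1,MT2} have used this method for random spaces. The idea of concentrating length near cut points is from \cite{CP}. What has to be added is a choice of weights for which the averaged bound \eqref{R2} is enough.

\begin{lemma}\label{packing} In an $N$-regular configuration, let $n\ge N$, $r_{n+1}\ge100\delta$ and $x\in B(0,1)$. A set of vertices of $C_\delta\cap B(x,5r_n)$ whose mutual $d_\delta$-distances exceed $50r_n$ has at most $C_0n$ elements. \end{lemma}

\begin{proof} If there are at least two such vertices, then each is joined to the complement of $B(x,20r_n)$ by an open path in $B(x,21r_n)$. These paths are disjoint, since otherwise two of the vertices would be at $d_\delta$-distance at most $42r_n$. So there are at most $M_n(x)\le C_0n$ of them. \end{proof}

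For $r_{n+1}<100\delta$, the total number of vertices in $B(0,1)$ is $\lesssim r_n^{-2}$. So, Lemmas \ref{regular} and \ref{packing} and Gromov's compactness criterion also give the tightness claimed after Definition \ref{limits}.

Gromov--Hausdorff convergence provides maps $x\mapsto x_\delta$ from $X$ to the vertices of $C_\delta$ such that $d_\delta(x_\delta,y_\delta)\to d(x,y)$ uniformly. Since $|u-v|\le d_\delta(u,v)$, one may pass to a subsequence along which $x_\delta\to\pi(x)$ for all $x\in X$, where $\pi\colon X\to B(0,1)$ is $1$-Lipschitz. Note also that $\diam X\le2$. By a \emph{trace}, I mean a subsequential Hausdorff limit of open paths in $C_\delta$; the paths need not be self-avoiding.

\begin{lemma}\label{cuts} After passing to a further subsequence, there are finite sets $P_k\subset\R^2$, $k\ge1$, with $Z_k\subset P_k$ and the following properties.
\begin{itemize}
\item[(i)] If $E$ is a trace with $\diam E>60r_k$, and $y\in E$, then there is $y'\in E\cap P_k$ with $9r_k\le|y-y'|\le21r_k$.
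\item[(ii)] For an absolute constant $C_1$, all $x\in B(0,1)$ and all $n\ge N$,
\begin{displaymath} \sum_{k=1}^n\#\big(P_k\cap B(x,10r_{k-1})\big)\le C_1n. \end{displaymath}
\end{itemize}
\end{lemma}

\begin{proof} Let $z\in Z_k$. Apply Menger's theorem to the graph of open vertices within distance $\delta$ of $A(z,10r_k,20r_k)$. This gives a set $P_k^\delta(z)$ of such vertices which meets every open crossing of the annulus, and whose cardinality is the maximal number of disjoint open crossings. For small $\delta$,
\begin{equation}\label{cutSize} \#P_k^\delta(z)\le M_k(x)\quad\text{whenever }|x-z|\le11r_{k-1}. \end{equation}
By \eqref{R2}, these cardinalities stay bounded as $\delta\to0$. Along a diagonal subsequence, each $P_k^\delta(z)$ thus converges to a finite, possibly empty, set $P_k(z)\subset A(z,10r_k,20r_k)$. Put $P_k:=Z_k\cup\bigcup_{z\in Z_k}P_k(z)$.

For (i), choose $z\in Z_k$ with $|y-z|\le r_k$. The paths converging to $E$ eventually cross $A(z,10r_k,20r_k)$, so $E$ meets $P_k(z)$. For (ii), only the points $z\in Z_k\cap B(x,11r_{k-1})$ contribute to the $k$-th term, and their number is bounded. Now use \eqref{cutSize} and \eqref{R2}. \end{proof}

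\begin{proof}[Proof of Theorem \ref{main2}] Fix $p>1$. The goal is a metric $d'$, quasisymmetrically equivalent to $d$, with $\calH^p(X,d')=0$. Choose $a\in(0,1/2)$, and put $b:=1/(1+a)$, so that
\begin{equation}\label{split} a<b<1\quad\text{and}\quad b+ab=1. \end{equation}
Since $p>1$, the number $a$ can be taken so small that
\begin{equation}\label{gain} \kappa:=b^p\exp\big(C_1(a/b)^p\big)<1. \end{equation}
Let $f\colon[0,\infty)\to[a,b]$ be a Lipschitz function with $f=b$ on $[0,1]$ and $f=a$ on $[2,\infty)$.

An \emph{itinerary} of length $n$ is a sequence $(y_1,\ldots,y_n)$ with $y_1\in P_1$ such that, for $k\ge2$, either $y_k=y_{k-1}$ or $y_k\in P_k$. The indices $k\ge2$ with $y_k\ne y_{k-1}$ are its \emph{jumps}. The \emph{value} of the itinerary at $x\in\R^2$ is
\begin{displaymath} a^{\#\text{jumps}}\prod_{k=1}^nf\left(\frac{|x-y_k|}{r_k}\right). \end{displaymath}
Let $w_n(x)$ be the largest value at $x$ of an itinerary of length $n$, and let $w_0:=1$. Repeating or deleting the last term of an itinerary shows that
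\begin{equation}\label{W1} a\,w_n\le w_{n+1}\le b\,w_n. \end{equation}
Since $\log f$ is Lipschitz and $\sum_{k\le n}r_k^{-1}\le2r_n^{-1}$, one also has
\begin{equation}\label{W2} |\log w_n(x)-\log w_n(x')|\lesssim|x-x'|/r_n. \end{equation}

For distinct $x,y\in X$, let $n(x,y)$ be the largest $n\ge0$ with $d(x,y)\le2r_n$, and set
\begin{displaymath} q(x,y):=w_{n(x,y)}(\pi(x))+w_{n(x,y)}(\pi(y)),\qquad q(x,x):=0. \end{displaymath}
The two terms are comparable by \eqref{W2}. Define
\begin{displaymath} d'(x,y):=\inf\Big\{\sum_{i=1}^mq(x_{i-1},x_i): x_0=x,\ x_m=y\Big\}, \end{displaymath}
where the infimum runs over all finite chains in $X$. The main point is that
\begin{equation}\label{chain} d'\sim q. \end{equation}
Granting this, $d'$ is a metric. Moreover, if $x\notin\{y,z\}$ and $l:=n(x,y)-n(x,z)$, then $d(x,y)/d(x,z)\sim\lambda^l$, whereas \eqref{W1} gives $d'(x,y)/d'(x,z)\lesssim\max\{a^l,b^l\}$. So $d'$ is quasisymmetrically equivalent to $d$.

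To prove \eqref{chain}, note that $d'\le q$, and fix a chain $x_0,\ldots,x_m$ from $x$ to $y\neq x$ with consecutive points distinct. Write $k:=n(x,y)$ and $n_i:=n(x_{i-1},x_i)$. Join $(x_{i-1})_\delta$ to $(x_i)_\delta$ by an open path of least diameter, and pass to a subsequence along which all these paths converge. This yields traces $E_i$ containing $\pi(x_{i-1})$ and $\pi(x_i)$, with $\diam E_i\le2r_{n_i}$. Their union $E$ is a limit of open paths from $x_\delta$ to $y_\delta$. Hence $E$ is a trace, and $\diam E\ge d(x,y)>2r_{k+1}$. In particular, Lemma \ref{cuts}(i) applies to $E$ at every scale $r_j$ with $j\ge k+2$.

Construct a binary tree of points of $E$, with generations indexed by $j\ge k+2$. The root is a point of $E\cap P_{k+2}$ within distance $21r_{k+2}$ of $\pi(x)$. A node $u$ of generation $j-1$ has two children. The first is $u$ itself, and the second is a point $u'\in E\cap P_j$ with $9r_j\le|u-u'|\le21r_j$. Every infinite branch $(u_j)$ converges to a point $e\in E$, and $|e-u_j|\le22r_{j+1}$. Consequently, if two branches first differ at generation $j$, then their limits are at least $8r_j$ apart.

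Choose a branch at random, taking at each step the first child with probability $b$, and the second with probability $ab$; this is legitimate by \eqref{split}. Let $\mu$ be the law of the limit point. Fix $i$ with $\mu(E_i)>0$, and a branch $(u_j)$ with limit $e\in E_i$. I claim that
\begin{equation}\label{mass} w_{n_i}(e)\ge ab\,w_{k+1}(e)\,\mu(E_i). \end{equation}
If $n_i\le k+1$, this is clear from \eqref{W1}. Otherwise, since $\diam E_i\le2r_{n_i}$, all branches with limit in $E_i$ begin with $u_{k+2},\ldots,u_{n_i}$. So $\mu(E_i)$ is at most the probability $\omega$ of this initial segment. Append the segment to an itinerary of length $k+1$ whose value at $e$ is $w_{k+1}(e)$. The result is an itinerary of length $n_i$. As $|e-u_j|\le r_j$, the root multiplies the value by at least $ab$, each first child multiplies it by $b$, and each second child by $ab$. Thus $w_{n_i}(e)\ge ab\,w_{k+1}(e)\,\omega$, and \eqref{mass} follows.

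By \eqref{W1} and \eqref{W2}, one has $w_{n_i}(e)\sim q(x_{i-1},x_i)$ and $w_{k+1}(e)\sim q(x,y)$. Therefore
\begin{displaymath} \sum_{i=1}^mq(x_{i-1},x_i)\gtrsim q(x,y)\sum_{i=1}^m\mu(E_i)\ge q(x,y), \end{displaymath}
and \eqref{chain} is proved.

It remains to estimate the dimension. Say that an itinerary $\mathbf c=(c_1,\ldots,c_n)$ \emph{follows} a point $x$ if $|x-c_k|\le2r_k$ for all $k$. Let $\calI_n$ be the set of itineraries of length $n$ which follow some point of $B(0,1)$. For $\mathbf c\in\calI_n$ with $J$ jumps, put $v(\mathbf c):=a^Jb^{n-1-J}$. Then
\begin{equation}\label{follow} \text{every }x\in B(0,1)\text{ is followed by some }\mathbf c\in\calI_n\text{ with }w_n(x)\le v(\mathbf c). \end{equation}
To see this, take an itinerary $(y_k)$ whose value at $x$ is $w_n(x)$. If $|x-y_k|\le2r_k$, keep $c_k:=y_k$. If not, replace $y_k$ by a point $c_k\in Z_k\cap B(x,r_k)$. When $y_k$ is kept and $y_k=y_{k-1}$, the point $y_{k-1}$ is also kept, and so $c_k=c_{k-1}$. Hence, at any jump $k$ of $\mathbf c$, either $y_k$ was replaced, or $k$ was a jump of $(y_k)$. In both cases $c_k\in P_k$, and the index $k$ contributed a factor of at most $a$ to $w_n(x)$. All other indices contributed at most $b$. This proves \eqref{follow}.

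For $\mathbf c\in\calI_{k-1}$, let $\nu(\mathbf c)$ be the number of its extensions in $\calI_k$ which have a jump at $k$. There is at most one other extension. Writing $\mathbf c|_j$ for the first $j$ terms of $\mathbf c$, induction on $n$ gives
\begin{equation}\label{kraft} \sum_{\mathbf c\in\calI_n}v(\mathbf c)^p\prod_{k=2}^n\big(b^p+a^p\nu(\mathbf c|_{k-1})\big)^{-1}\le\#\calI_1<\infty. \end{equation}
Suppose that $\mathbf c\in\calI_n$ follows $x\in B(0,1)$. Any extension counted by $\nu(\mathbf c|_{k-1})$ ends at a point of $P_k\cap B(c_{k-1},4r_{k-1})\subset P_k\cap B(x,10r_{k-1})$. So, by Lemma \ref{cuts}(ii) and \eqref{gain}, for $n\ge N$,
\begin{displaymath} \prod_{k=2}^n\big(b^p+a^p\nu(\mathbf c|_{k-1})\big)\le b^{p(n-1)}\exp\big((a/b)^pC_1n\big)\lesssim\kappa^n. \end{displaymath}
Inserting this into \eqref{kraft} yields $\sum_{\mathbf c\in\calI_n}v(\mathbf c)^p\lesssim\kappa^n$.

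Finally, by \eqref{follow}, the space $X$ is covered by the sets
\begin{displaymath} X_{\mathbf c}:=\{x\in X:|\pi(x)-c_n|\le2r_n\text{ and }w_n(\pi(x))\le v(\mathbf c)\},\qquad\mathbf c\in\calI_n. \end{displaymath}
Letting $\delta\to0$ in Lemma \ref{packing} shows that $X_{\mathbf c}$ contains at most $C_0n$ points with mutual distances exceeding $50r_n$. Hence $X_{\mathbf c}$ is a union of at most $C_0n$ sets of $d$-diameter at most $100r_n\le2r_{n-1}$. By \eqref{W1}, each of these sets has $d'$-diameter $\lesssim v(\mathbf c)\le b^{n-1}$. The sum of the $p$-th powers of the $d'$-diameters over the whole cover is therefore $\lesssim n\kappa^n$, which tends to zero. So $\calH^p(X,d')=0$. Since $p>1$ was arbitrary, $\Cdim X=1$. \end{proof}

\end{document}
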